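\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\load}{load}

\title{Near-Optimal Distance Labeling for Planar Graphs\\ under Multiple Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-fault distance labeling of a graph $G$ gives each vertex a label so that, for any set $F$ of at most $k$ vertices, the exact $u$-to-$v$ distance in $G\setminus F$ is determined by the labels of $u$, $v$ and $F$. For directed weighted planar graphs, the best known label size was $O(n^{2/3})$ for one fault, and nothing nontrivial was known for two. We obtain size $\Ot(\sqrt n)$ for every constant $k$. Up to polylogarithmic factors, this matches the lower bound that holds without faults. We also obtain size $n^{1/2+o(1)}$ for $k=n^{o(1)}$, and size $O(n^{1-\delta})$, for some $\delta>0$, with no limit on the number of faults. The constructions rely only on separators: for constant $k$ they give labels of size $\Ot(w)$ in every directed weighted graph of treewidth $w$.
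\end{abstract}

\section{Introduction}

A distance labeling scheme distributes the metric of a graph among its vertices, so that a distance can be computed from the labels of its two endpoints alone. In the fault-tolerant version, a query also names a set $F$ of failed vertices and supplies their labels, and the answer must be the distance in $G\setminus F$. The basic question is how much longer the labels have to be in order to tolerate faults.

For planar graphs this question was studied by Bar-Natan, Charalampopoulos, Gawrychowski, Mozes and Weimann~\cite{BCGMW}. They gave labels of size $O(n^{2/3})$ for a single fault, whereas $\tilde\Theta(\sqrt n)$ is the right bound without faults.\footnote{The notation $\Ot$ and $\tilde\Theta$ hides factors polylogarithmic in $n$. For a constant number $k$ of faults, the exponent of the logarithm may depend on $k$.} They asked whether this gap is necessary, and whether any nontrivial scheme tolerates more than one fault. We answer both questions by showing that a constant number of faults costs only a polylogarithmic factor.

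Label sizes are measured in machine words. A word has $\Omega(\log n)$ bits and can hold the length of any simple path. All size bounds are for the largest label, and all queries are answered correctly.

\subsection{Related work}

\paragraph{Labels without faults.}
Gavoille et al.~\cite{GPPR} showed that exact distance labels have size $\tilde\Theta(\sqrt n)$ in weighted planar graphs, and that they require $\Omega(n)$ bits in general graphs. These lower bounds apply to our problem by taking $F=\emptyset$.

\paragraph{Fault-tolerant labels for planar graphs.}
As far as we know, the bound of~\cite{BCGMW} has remained the best one for exact distances. Much shorter labels are known for $(1+\eps)$-approximate distances. Abraham et al.~\cite{ACG} obtained polylogarithmic size for any number of faults in undirected planar graphs, and Boneh et al.~\cite{BoCGMW} did so for one fault in directed planar graphs.

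\paragraph{Fault-tolerant labels for other graphs.}
For treewidth $w$, Courcelle and Twigg~\cite{CT} gave exact labels of size $\Ot(w^2)$ that tolerate any number of faults. In planar graphs this can be as large as the graph itself. For undirected unweighted graphs and $k$ edge faults, Bodwin and Parter~\cite{BP} gave exact labels of size $\Ot(n^{2-1/2^{k-1}})$; their scheme needs no labels on the failed edges. Constant-approximate labels for undirected graphs were recently given by Haeupler et al.~\cite{HLRS} for edge faults and by Long~\cite{Long} for vertex faults.

\paragraph{Oracles.}
In the centralized setting, directed graphs have exact oracles of size $\Ot(n^2)$ and query time $\Ot(1)$ for one fault~\cite{DTCR,BK} and for two faults~\cite{DP}. See~\cite{DR,DG} for multiple edge faults in undirected graphs, and~\cite{CMT} for multiple vertex faults in planar graphs.

\subsection{Our results}

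We state our bounds in terms of the height $h$ of an elimination forest of the graph (see Section~\ref{sec:prelim}). One can take $h=O(\sqrt n)$ for planar and minor-free graphs, and $h=O(w\log n)$ for treewidth $w$. All graphs are directed and weighted.

\begin{itemize}
\item Section~\ref{sec:labels} reduces fault-tolerant labeling to the construction of a combinatorial object that we call a \emph{watch system}. Separators play no role in constructing this object.

\item Section~\ref{sec:constant} proves the main result: for every constant $k$ there are $k$-fault labels of size $\Ot(h)$, with query time $\Ot(h)$ and polynomial preprocessing time (Theorem~\ref{thm:main}). The size is thus $\Ot(\sqrt n)$ for planar graphs, $\Ot(w)$ for treewidth $w$, and $\Ot(n)$ for general graphs. By~\cite{GPPR}, each of these is optimal up to polylogarithmic factors.

\item Section~\ref{sec:many} lets $k$ grow. For every $\eps>0$ there is a constant $C$ such that size $O(k^Chn^\eps)$ suffices for all $k$ (Theorem~\ref{thm:many}). It follows that planar graphs have labels of size $O(n^{1-\delta})$ that tolerate arbitrarily many faults (Theorem~\ref{thm:all}).
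\end{itemize}

Several ingredients are borrowed. Splitting a path at its highest separator vertex comes from~\cite{GPPR}, interval labels for ancestry from~\cite{KNR}, and balancing by repeated doubling from Clarkson~\cite{Clarkson}. Lemma~\ref{lem:core} combines random vertex priorities, as used by Bernstein and Karger~\cite{BK}, with a form of heavy-path decomposition~\cite{ST}. The random deletions in Lemma~\ref{lem:few} are in the spirit of Weimann and Yuster~\cite{WY}. Lemma~\ref{lem:three} uses the observation, central to Duan and Ren~\cite{DR}, that the most damaging fault set meets every shorter replacement path. Erasure codes were used in fault-tolerant labels by Long et al.~\cite{LPS}.

Our dependence on $k$ is poor. The exponent of the logarithm in Theorem~\ref{thm:main} is $(2k)^{O(k)}$, the constant $C$ is large, and $\delta$ is tiny. Whether planar graphs admit labels of size $\sqrt n\cdot\mathrm{poly}(k,\log n)$ remains open. We also do not address the fast preprocessing and the path counting that~\cite{BCGMW} provide for one fault.

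\section{Preliminaries}\label{sec:prelim}

Let $G$ be a directed graph on a set $V$ of $n\ge3$ vertices, with edge lengths and no negative cycles. We may assume that there are no loops or parallel edges. We make the lengths non-negative using vertex potentials, and each vertex stores its own potential. We then perturb the lengths infinitesimally, so that they are positive and distinct paths with the same endpoints have distinct lengths. The perturbation serves only to choose paths; the labels store unperturbed lengths.

\paragraph{Paths.}
Paths are simple and directed, and may consist of one vertex. We identify a path with its vertex set when convenient. The subpath of $P$ from $x$ to $y$ is $P[x,y]$, and a round bracket excludes the corresponding endpoint. The \emph{interior} of a path is what remains after removing its endpoints, and may be empty. A path is a prefix and a suffix of itself. A family of paths is \emph{closed} if it contains all subpaths of its members.

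We write $\pi_H(a,b)$ for the shortest $a$-to-$b$ path in a subgraph $H$, when there is one. Its subpaths are also shortest paths in $H$. Throughout, $k\ge1$ is the bound on the number of faults. A \emph{replacement path} is a path $\pi_{G\setminus F}(a,b)$ with $|F|\le k$. The replacement paths form a closed family of size at most $n^2(n+1)^k$.

\paragraph{Elimination forests.}
An \emph{elimination forest} of $G$ is a rooted forest on $V$ such that one endpoint of every edge of $G$ is an ancestor of the other. Its \emph{height} $h$ is the largest number of vertices on a root-to-leaf path. Note that $G$ has at most $2hn$ edges. Every path $P$ of $G$ has a unique vertex that is an ancestor of all its other vertices. We call it the \emph{top} of $P$ and write $\tp(P)$.

To obtain such a forest, arrange a balanced separator in a chain and recursively attach the remaining components below it. This gives $h=O(\sqrt n)$ for planar graphs~\cite{LT} and for graphs excluding a fixed minor~\cite{AST}, and $h=O(w\log n)$ for treewidth $w\ge1$.

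\paragraph{Masses.}
A \emph{mass function} assigns a positive integer $\mu(z)$ to every vertex $z$, with total at most $3n$. The mass $\mu(S)$ of a set or path $S$ is the sum of the masses of its vertices. When sampling, we think of $z$ as owning $\mu(z)$ \emph{tokens}. Masses are unrelated to edge lengths. Their purpose is to turn a bound on the average label into a bound on the largest one.

\section{From Watch Systems to Labels}\label{sec:labels}

\paragraph{Warm-up.}
Without faults, it is enough for each vertex to store its distances to and from its ancestors, because a shortest path can be split at its top. With faults, there are too many possible paths between a vertex and an ancestor. Our plan is to cut each replacement path into pieces that come from a dictionary with few paths per pair of endpoints. Every cut is made inside a subpath that some failed vertex \emph{watches}. That vertex supplies the way from the cut to the top of each of the two adjacent pieces. We need the dictionary to be small, and we need each vertex to watch little.

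\paragraph{Watch systems.}
Fix a mass function $\mu$. A \emph{watch system} $N$ assigns a set $N(\sigma)\subseteq V$, possibly empty, to every path $\sigma$. The vertices of $N(\sigma)$ are said to \emph{watch} $\sigma$. The system has \emph{cost} at most $\gamma$ if there is a function $\lambda:V\to\mathbb R_{\ge0}$ with $\sum_z\lambda(z)\le\gamma n$ such that every $x$-to-$y$ replacement path $P$ satisfies
\begin{equation}\label{eq:cost}
\sum_{\sigma\text{ prefix of }P}\mu(N(\sigma))\le\lambda(x)
\qquad\text{and}\qquad
\sum_{\sigma\text{ suffix of }P}\mu(N(\sigma))\le\lambda(y).
\end{equation}
Unions and containments of systems are taken path by path. The cost of a union is at most the sum of the costs.

A path is \emph{$F$-quiet} if no subpath of its interior is watched by a vertex of $F$. This property is preserved when we pass to a subpath, to a subset of $F$, or to a smaller system. An $a$-to-$b$ path is \emph{quiet} if, for some $F$ with $|F|\le k$, it equals $\pi_{G\setminus F}(a,b)$ and is $F$-quiet. The quiet paths form a closed family, which is our dictionary. The \emph{multiplicity} of $N$ is the largest number of quiet $a$-to-$b$ paths over all pairs $(a,b)$.

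For the rest of this section, suppose that every mass function has a watch system of cost at most $\gamma$ and multiplicity at most $q$, where $\gamma\ge1$. We may assume $q\le n$, since otherwise all of $G$ fits in $O(hq)$ words.

\paragraph{Records.}
Fix a watch system. A quiet path is \emph{rising} if its top is its last vertex, and \emph{falling} if its top is its first vertex. At most $hq$ rising paths start at a given vertex, and at most $hq$ falling paths end there.

Prefixes of falling paths are falling. Hence the falling paths are the nodes of a forest in which the parent of a path is obtained by deleting its last vertex. The rising paths form a similar forest, in which we delete the first vertex. Traverse both forests in one depth-first search, and give every node the interval between its entry and exit times. The \emph{record} of a node consists of the endpoints of its path, the length of the path, and its interval. A record takes $O(1)$ words.

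A falling path contains a vertex $f$ if and only if one of its prefixes ends at $f$. This happens if and only if its interval is contained in that of a falling path ending at $f$. In the same way, a rising path contains $f$ if and only if its interval is contained in that of a rising path starting at $f$.

\paragraph{The label.}
The labels are built in $T=k\lceil\log_2(4n)\rceil$ rounds, starting with $\mu\equiv1$. In each round we take a watch system $N$ for the current $\mu$. Let $\load(z)$ be the number of pairs $(P,\sigma)$ such that $z\in N(\sigma)$ and either $P$ is rising with prefix $\sigma$, or $P$ is falling with suffix $\sigma$. Call $z$ \emph{overloaded} if $\load(z)>2hq\gamma T$. The round contributes the following to the label of $z$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:own} The records of the rising paths that start at $z$ and of the falling paths that end at $z$. Space: $O(hq)$.
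\item\label{it:watch} If $z$ is not overloaded, then for every pair $(P,\sigma)$ counted by $\load(z)$:
\begin{itemize}
\item if $P$ is rising with prefix $\sigma$, the record of the suffix of $P$ that starts at $\tp(\sigma)$;
\item if $P$ is falling with suffix $\sigma$, the record of the prefix of $P$ that ends at $\tp(\sigma)$.
\end{itemize}
Space: $O(hq\gamma T)$.
\end{enumerate}
At the end of the round we double the mass of every overloaded vertex. Over all rounds, a label has size $O(hq\gamma T^2)$.

\begin{lemma}\label{lem:round}
The total mass never exceeds $3n$. For every $F$ with $|F|\le k$, there is a round in which no vertex of $F$ is overloaded.
\end{lemma}

\begin{proof}
In a given round, apply the first inequality of~\eqref{eq:cost} to all rising paths and the second to all falling paths. This gives
\[
\sum_z\mu(z)\load(z)\le 2hq\sum_x\lambda(x)\le 2hq\gamma\,\mu(V).
\]
So the overloaded vertices have mass at most $\mu(V)/T$, and the total mass stays at most $n(1+1/T)^T\le3n$. Consequently each vertex is overloaded in at most $\log_2(3n)<T/k$ rounds.
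\end{proof}

\paragraph{The query.}
Consider a query $(u,v,F)$, where $u\ne v$ and $u,v\notin F$. Collect all records in the labels of $F\cup\{u,v\}$. Discard a record if its interval is contained in the interval of a record from item~\ref{it:own} of some $f\in F$ in the same round. Turn each remaining record into an edge with the stored endpoints and length. Return the $u$-to-$v$ distance in the resulting graph. With sorting and Dijkstra's algorithm, this takes time near-linear in the total size of the labels.

\paragraph{Correctness.}
A record is discarded exactly when its path meets $F$, so the answer is never too small. It remains to show that $R=\pi_{G\setminus F}(u,v)$, if it exists, is a concatenation of paths whose records were collected. Work in the round given by Lemma~\ref{lem:round}.

Mark the subpaths of $R$ that are watched by a vertex of $F$, and also mark the one-vertex paths $u$ and $v$. Let $\sigma_0=u,\sigma_1,\dots,\sigma_m=v$ be the inclusion-minimal marked subpaths, in their order along $R$. By minimality, both their first vertices and their last vertices advance strictly.

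Let $S_i$ be the subpath of $R$ from the first vertex of $\sigma_{i-1}$ to the last vertex of $\sigma_i$. We claim that $S_i$ is $F$-quiet. Otherwise its interior contains a marked subpath, and hence some $\sigma_j$. Comparing first vertices gives $j>i-1$, and comparing last vertices gives $j<i$, which is impossible. Thus all subpaths of $S_i$ are quiet.

Let $t_i=\tp(S_i)$. If $t_i\in\sigma_{i-1}$, then $t_i=\tp(\sigma_{i-1})$. Otherwise, the prefix of $S_i$ ending at $t_i$ is a rising path that has $\sigma_{i-1}$ as a prefix. In that case the record of $R[\tp(\sigma_{i-1}),t_i]$ is stored in item~\ref{it:own} of $u$ if $i=1$, and in item~\ref{it:watch} of a failed vertex watching $\sigma_{i-1}$ if $i>1$. Symmetrically, either $t_i=\tp(\sigma_i)$, or the record of $R[t_i,\tp(\sigma_i)]$ is stored by $v$ or by a failed vertex. Therefore the vertices
\[
u=\tp(\sigma_0),\ t_1,\ \tp(\sigma_1),\ \dots,\ t_m,\ \tp(\sigma_m)=v
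\]
appear on $R$ in this order, and every two consecutive ones are equal or joined by a collected subpath of $R$. This proves the following reduction.

\begin{theorem}\label{thm:reduction}
Suppose that $G$ has an elimination forest of height $h$, and that every mass function has a watch system of cost at most $\gamma$ and multiplicity at most $q$, where $\gamma\ge1$. Then $G$ has $k$-fault distance labels of size $O(k^2hq\gamma\log^2n)$. A query takes time near-linear in the total size of its labels.
\end{theorem}

\section{Labeling for a Constant Number of Faults}\label{sec:constant}

We now show that, for constant $k$, every graph has watch systems of polylogarithmic cost and multiplicity.

\paragraph{Cores.}
The building block lets the last vertex of a path watch a subpath, called a \emph{core}, which seldom changes as the path grows. If two prefixes of a path have the same core, then any path that follows the shorter prefix contains a subpath watched by the end of the longer one.

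\begin{lemma}\label{lem:core}
Let $\mu$ be a mass function and $\cQ$ a closed family of paths. Let $B\ge2$ and $D\ge1$ be integers with $B^D\ge\max\{|\cQ|,6n\}$, and put $\kappa=(D+1)^3$. There is a watch system of cost $O(B^4D^4)$, and there are subpaths $c^+(Q)$ and $c^-(Q)$ of each $Q\in\cQ$, such that for all $Q\in\cQ$:
\begin{enumerate}
\item The last vertex of $Q$ watches $c^+(Q)$, and the first vertex of $Q$ watches $c^-(Q)$.
\item As $Q'$ runs through the prefixes of $Q$ in increasing order, $c^+(Q')$ changes fewer than $\kappa$ times. The same holds for $c^-$ and suffixes.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $c^+$ and a system for it. The system for $c^-$ is obtained by reversing all edges, and we take the union of the two.

\emph{Ranks.} Give each token an independent non-negative integer rank, which is at least $i$ with probability $B^{-i}$. The rank $r(z)$ of a vertex is the largest rank of its tokens. Put $\Lambda=\ln(8(D+1)B^D)=O(D\log B)$. With probability at least $1/4$, the following hold.
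\begin{enumerate}[label=(\alph*)]
\item\label{r:sum} All ranks are at most $D$, and $\sum_zB^{r(z)}\le12(D+1)n$.
\item\label{r:path} If $Q\in\cQ$ has maximum rank $i$, then $\mu(Q)\le\Lambda B^{i+1}$, and $Q$ has at most $\Lambda B$ vertices of rank $i$.
\end{enumerate}
Indeed, some rank exceeds $D$ with probability at most $3n/B^{D+1}\le1/4$. The sum of $B^{\mathrm{rank}}$ over the tokens of rank at most $D$ has expectation at most $3(D+1)n$, so it exceeds $12(D+1)n$ with probability at most $1/4$. Now fix $Q$ and $i\le D$. If $\mu(Q)>\Lambda B^{i+1}$, the probability that no token of $Q$ has rank above $i$ is at most $e^{-\Lambda}$. The same bound holds conditioned on $Q$ having more than $\Lambda B$ tokens of rank at least $i$, since each of these has rank above $i$ with probability $1/B$. The sum over all $Q$ and $i$ is at most $2|\cQ|(D+1)e^{-\Lambda}\le1/4$. Fix ranks satisfying \ref{r:sum} and~\ref{r:path}. The \emph{leader} of a path is its first vertex of maximum rank.

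\emph{Levels.} An \emph{extension} of $\sigma\in\cQ$ is a member of $\cQ$ that has $\sigma$ as a prefix. If $\sigma$ has $s$ extensions, its \emph{level} is $\ell(\sigma)=\lfloor\log_Bs\rfloor\in\{0,\dots,D\}$. Extending a path cannot increase its level. We will use the following fact.
\begin{enumerate}[label=(\alph*),start=3]
\item\label{r:level} Any set of extensions of $\sigma$ that all have level $\ell(\sigma)$ has fewer than $B$ maximal elements in the prefix order.
\end{enumerate}
To see this, note that the maximal elements have pairwise disjoint sets of extensions, each of size at least $B^{\ell(\sigma)}$, while $\sigma$ has fewer than $B^{\ell(\sigma)+1}$ extensions.

\emph{The construction.} Let $Q\in\cQ$ have leader $x$ and last vertex $z$. The vertices $z'\in Q[x,z]$ with $\ell(Q[x,z'])=\ell(Q[x,z])$ form a suffix $I$ of $Q$. Let $y$ be the leader of $I$, and define $c^+(Q)=Q[x,y]$. Let $N(\sigma)$ be the set of last vertices of the paths $Q\in\cQ$ with $c^+(Q)=\sigma$. Property~1 holds by definition.

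For property~2, extend $Q$ by one vertex. If $x$ changes, its rank increases. If $x$ does not change, then $\ell(Q[x,z])$ decreases or stays the same. If it also stays the same, then $I$ gains one vertex, and $y$ changes only if its rank increases. So the triple $(r(x),-\ell(Q[x,z]),r(y))$ never decreases lexicographically, and it increases whenever the core changes. It has at most $\kappa$ values.

\emph{The cost.} Call $W\in\cQ$ a \emph{witness} for $\sigma$ if $c^+(W)=\sigma$ and the leader of $W$ is its first vertex. In the notation above $c^+(Q)=c^+(Q[x,z])$, so every vertex of $N(\sigma)$ is the last vertex of a witness for $\sigma$. Suppose that $\sigma$ goes from $x$ to $y$. Then a witness for $\sigma$ is an extension of $\sigma$ of the same level, its maximum rank is $r(x)$, and the maximum rank of its suffix from $y$ is $r(y)$.

Let $P$ be any path starting at $x$, and consider those of its prefixes that lie in $\cQ$ and have a given level. All their witnesses extend the shortest of these prefixes. By~\ref{r:level}, they are prefixes of fewer than $B$ maximal witnesses, and by~\ref{r:path} each of those has mass at most $\Lambda B^{r(x)+1}$. Hence the masses of the last vertices of all these witnesses, counted with repetition, sum to at most $\Lambda B^{r(x)+2}$. A path is a witness for at most one $\sigma$, so summing over the levels gives
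\[
\sum_{\sigma\text{ prefix of }P}\mu(N(\sigma))\le(D+1)\Lambda B^{r(x)+2}.
\]

Next let $P$ be any path ending at $y$, and let $\sigma$ be a suffix with $N(\sigma)\ne\emptyset$. The set $N(\sigma)$ is covered by the suffixes from $y$ of fewer than $B$ maximal witnesses, so $\mu(N(\sigma))\le\Lambda B^{r(y)+2}$. Moreover, $\sigma$ lies in $\cQ$ and starts with a vertex of its maximum rank. There are at most $\Lambda B$ such suffixes of any given maximum rank, by~\ref{r:path} applied to the longest of them. Therefore
\[
\sum_{\sigma\text{ suffix of }P}\mu(N(\sigma))\le(D+1)\Lambda^2B^{r(y)+3}.
\]
Thus~\eqref{eq:cost} holds with $\lambda(z)=(D+1)\Lambda^2B^{r(z)+3}$. By~\ref{r:sum}, the cost is $O(D^2\Lambda^2B^3)=O(B^4D^4)$.
\end{proof}

\paragraph{Removing one fault at a time.}
To bound the multiplicity, we show that quiet paths rarely pass through the places where other, similar fault sets first hit the shortest path. These places can then be deleted in bulk, which leaves one fault fewer. Since the deletions change the graph, we prove the statement for many subgraphs at once. Define
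\[
e_0=0,\qquad e_j=(2j-1)(e_{j-1}+7).
\]

\begin{lemma}\label{lem:few}
Let $k$ be a constant and $0\le j\le k$. Let $\mu$ be a mass function and $\cH$ a family of $n^{O(1)}$ subgraphs of $G$. There is a watch system of cost $O(\log^4n)$ such that, for all $H\in\cH$ and all $a,b$, the set
\[
\{\pi_{H\setminus F}(a,b)\ :\ |F|\le j,\ \pi_{H\setminus F}(a,b)\text{ exists and is $F$-quiet}\}
\]
has size $O(\log^{e_j}n)$.
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$ the empty system works. Let $j\ge1$ and put $d=e_{j-1}+7$. Let $N_0$ be the system of Lemma~\ref{lem:core} for the family of all shortest paths in the graphs of $\cH$, with $B=2$ and $D=O(\log n)$. Thus $\kappa=O(\log^3n)$.

Given $(H,a,b)$, the \emph{type} of $F$ is the number of its vertices on $\pi_H(a,b)$. Sets of type $0$ contribute only the path $\pi_H(a,b)$. We construct systems $N_0\subseteq N_1\subseteq\dots\subseteq N_j$ such that, for $1\le p\le j$,
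\begin{equation}\label{eq:type}
\text{under $N_p$, the sets of type $p$ contribute $O(\log^{(2p-1)d}n)$ paths for each $(H,a,b)$.}
\end{equation}
Enlarging a system preserves this bound, so $N_j$ will prove the lemma. Suppose that $N_{p-1}$ has been constructed.

\emph{Classes.} Fix $(H,a,b)$, and write $P=\pi_H(a,b)$ and $R_F=\pi_{H\setminus F}(a,b)$. Consider the sets $F$ of size at most $j$ and type $p$ for which $R_F$ exists and is $F$-quiet under $N_{p-1}$. Let $f_F$ and $g_F$ be the first and last vertices of $F$ on $P$. Both lie in the interior of $P$. Divide these sets into classes according to the pair
\[
\bigl(c^+(P(a,f_F]),\ c^-(P[g_F,b))\bigr).
\]
There are at most $\kappa^2=O(\log^6n)$ classes. Fix a class, with pair $(\alpha,\omega)$. For every $F$ in the class, $f_F$ watches $\alpha$ and $g_F$ watches $\omega$. So neither $\alpha$ nor $\omega$ is a subpath of the interior of $R_F$. Let $Y$ be the set of the vertices $f_F$, and $\cC$ the set of the paths $R_F$, as $F$ ranges over the class.

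\emph{Few paths of $\cC$ pass through a vertex of $Y$.} Let $y=f_{F'}\in Y$, and suppose that $y\in R_F$ for some $F$ in the class. Then $y\notin F$, so there are three cases.
\begin{enumerate}
\item $y$ precedes $f_F$ on $P$. Then $P[a,y]$ avoids $F$, so it equals $R_F[a,y]$. But $\alpha$ is a subpath of $P(a,y]$, so it lies in the interior of $R_F$. This is impossible.
\item $y$ follows $g_F$ on $P$. Then $P[y,b]$ avoids $F$, so it equals $R_F[y,b]$. But $\omega$ is a subpath of $P[g_{F'},b)$, and hence of $P[y,b)$. This is also impossible.
\item $y$ lies strictly between $f_F$ and $g_F$. Then, for some $1\le p'\le p-1$, the set $F$ has type $p'$ for $(H,a,y)$ and type $p-p'$ for $(H,y,b)$. The paths $R_F[a,y]$ and $R_F[y,b]$ are shortest in $H\setminus F$ and are $F$-quiet. By~\eqref{eq:type} for $p'$ and $p-p'$, there are $O(\log^{(2p-2)d}n)$ possibilities for this pair of paths.
\end{enumerate}
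Hence each vertex of $Y$ lies on at most $\Delta$ paths of $\cC$, for some $1\le\Delta=O(\log^{(2p-2)d}n)$.

\emph{Deleting the first faults.} Select each path of $\cC$ independently with probability $1/(2\Delta)$. Let $X$ be the set of vertices of $Y$ that lie on no selected path. Say that $X$ \emph{serves} $F$ if $f_F\in X$ and $R_F\cap X=\emptyset$. This happens whenever $R_F$ is selected and no path through $f_F$ is. Since $f_F\notin R_F$, its probability is at least
\[
\frac1{2\Delta}\Bigl(1-\frac1{2\Delta}\Bigr)^{\Delta}\ge\frac1{4\Delta}.
\]
The class has $n^{O(1)}$ members, so we can fix $O(\Delta\log n)$ sets $X$ that together serve all of them. If $X$ serves $F$, then
\begin{equation}\label{eq:delete}
R_F=\pi_{(H\setminus X)\setminus(F\setminus X)}(a,b)
\qquad\text{and}\qquad |F\setminus X|\le j-1.
\end{equation}

Let $\cH'$ consist of all the graphs $H\setminus X$ so obtained, over all $(H,a,b)$ and all classes. It has $n^{O(1)}$ members. Apply the induction hypothesis for $j-1$ to $\cH'$, and let $N_p$ be the union of the resulting system with $N_{p-1}$.

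Suppose that $F$ has type $p$ and $R_F$ is $F$-quiet under $N_p$. It is then $F$-quiet under $N_{p-1}$, so $F$ belongs to a class and is served by some $X$. The path $R_F$ is also $(F\setminus X)$-quiet. By~\eqref{eq:delete} and the induction hypothesis, it is one of $O(\log^{e_{j-1}}n)$ paths determined by $(H\setminus X,a,b)$. The total for $(H,a,b)$ is therefore
\[
O(\log^6n\cdot\Delta\log n\cdot\log^{e_{j-1}}n)=O(\log^{(2p-1)d}n),
\]
which proves~\eqref{eq:type}. Finally, $N_j$ is a union of a constant number of systems of cost $O(\log^4n)$.
\end{proof}

Taking $j=k$ and $\cH=\{G\}$ gives cost $O(\log^4n)$ and multiplicity $O(\log^{e_k}n)$. All families in the construction have polynomial size and can be listed by enumerating fault sets. Each random choice succeeds with constant probability and can be checked in polynomial time. Theorem~\ref{thm:reduction} now yields the main result.

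\begin{theorem}\label{thm:main}
Let $k$ be a constant, and let $G$ be an $n$-vertex directed weighted graph without negative cycles, given with an elimination forest of height $h$. In expected polynomial time, one can compute labels of size $O(h\log^{e_k+6}n)$ with the following property. For all $u,v$ and all $F$ with $|F|\le k$, the $u$-to-$v$ distance in $G\setminus F$ can be computed from the labels of $F\cup\{u,v\}$ in time $\Ot(h)$. In particular, for planar graphs the label size and the query time are $\Ot(\sqrt n)$.
\end{theorem}

\begin{remark}
Edge faults are handled by subdividing every edge and giving the edge the label of its new vertex. The new vertices can be added to the elimination forest as leaves, so $h$ grows by at most one.
\end{remark}

\section{Labeling for Many Faults}\label{sec:many}

For a polynomial dependence on $k$, we replace the induction on the number of faults by an induction on the mass of a path. We use Lemma~\ref{lem:core} with $B$ a small power of $n$, so that $D$ and $\kappa$ are constants.

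\paragraph{Paths with three parts.}
The next lemma controls the growth of the multiplicity in one step of the induction.

\begin{lemma}\label{lem:three}
Let $\cQ$ be a closed family with at most $\theta\ge1$ paths for each ordered pair of endpoints. Suppose that a watch system contains the system of Lemma~\ref{lem:core} for $\cQ$. Then, for all $a,b$, there are at most $(12k\theta)^{6\kappa}$ quiet $a$-to-$b$ paths whose interior vertices can be partitioned into at most three subpaths from $\cQ$.
\end{lemma}

\begin{proof}
Let $\cC$ be the set of these paths. For each of them, fix a partition into three parts, some of which may be empty. We shrink $\cC$ step by step. For $i\in\{1,2,3\}$ we maintain a path $S_i$, initially empty, that is a subpath of the $i$th part of every remaining member.

Suppose that $|\cC|\ge2$. Let $R$ be the member of greatest length, and choose $F$ with $|F|\le k$ such that $R=\pi_{G\setminus F}(a,b)$ is $F$-quiet. Every other member is shorter than $R$, so its interior meets $F$. Hence there are $z\in F$ and an index $i$ such that $z$ lies in the $i$th part of at least $(|\cC|-1)/(3k)\ge|\cC|/(6k)$ members. Keep only these members.

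If $S_i$ is empty, put $s_i=z$, let $S_i$ consist of this vertex, and end the step. Otherwise $z\notin S_i$, because $S_i$ is a subpath of $R$. In each kept member, the subpath between $s_i$ and $z$ belongs to $\cQ$. Counting both directions, it has at most $2\theta$ possible values. Keep only the members with the most frequent value $Q$, and extend $S_i$ along $Q$ up to $z$. This ends the step.

Suppose that $Q$ goes from $s_i$ to $z$. The suffix $Q'$ of the old $S_i$ that starts at $s_i$ is a prefix of $Q$. The vertex $z$ watches $c^+(Q)$. It does not watch $c^+(Q')$, since that path lies in the interior of the $F$-quiet path $R$. Thus $c^+(Q)\ne c^+(Q')$. For a fixed $i$, the successive paths $Q$ of this kind extend one another, so Lemma~\ref{lem:core} allows at most $\kappa-1$ such steps. By the same argument with $c^-$, there are at most $\kappa-1$ steps in which $Q$ goes from $z$ to $s_i$.

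The process therefore stops after fewer than $6\kappa$ steps, with at most one path left. Each step keeps at least a $1/(12k\theta)$ fraction of $\cC$.
\end{proof}

\paragraph{Increasing the mass.}
Fix $0<\eps\le1$, and let the hidden constants depend on $\eps$. Put $D=\lceil15/\eps\rceil$, $B=\lceil n^{3/D}\rceil$ and $\kappa=(D+1)^3$. Then $B^D\ge n^3\ge6n$ and $B^4=O(n^{4\eps/5})$. Define
\[
q_0=1,\qquad q_{i+1}=\bigl(12k(q_i+1)\bigr)^{6\kappa}.
\]
By induction, $q_i\le(24k)^{(12\kappa)^i}$.

\begin{lemma}\label{lem:scales}
If $q_D<n$, then every mass function has a watch system of multiplicity at most $q_D$ and cost $O(B^4+B^2k^2\log^2n)$.
\end{lemma}

\begin{proof}
We construct $N_0\subseteq\dots\subseteq N_D$ so that, under $N_i$, each ordered pair is joined by at most $q_i$ quiet paths whose interior has mass less than $B^i$. Since $B^D>3n$, the system $N_D$ then has multiplicity at most $q_D$. For $i=0$ the interior must be empty, so the empty system works.

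Suppose that $N_i$ is given, and put $L=B^i$. Let $K$ be a sufficiently large constant times $k\log n$. Sample each token independently with probability $\min\{1,K/L\}$, and let $Z$ be the set of vertices that own a sampled token. By Chernoff bounds, a union bound over all replacement paths, and Markov's inequality, we can fix $Z$ so that:
\begin{itemize}
\item every replacement path of mass at least $L$ meets $Z$;
\item every replacement path of mass less than $BL$ has $O(BK)$ vertices in $Z$;
\item $|Z|\le12nK/L$.
\end{itemize}

Write $\pi^m(x,y)$ for the shortest $x$-to-$y$ path in $G$ among those of mass less than $m$. We obtain $N_{i+1}$ by adding two systems to $N_i$.

In the first, every replacement path of mass less than $BL$ from a vertex $x\in Z$ to a vertex $y\in Z$ is watched by the vertices of $\pi^{2BL}(x,y)$. In this system a path has $O(BK)$ watched prefixes, and none unless it starts in $Z$. The symmetric statement holds for suffixes. So~\eqref{eq:cost} holds with $\lambda=O(B^2KL)$ on $Z$ and $\lambda=0$ elsewhere, and the cost is $O(B^2K^2)$.

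The second is the system of Lemma~\ref{lem:core} for the family $\cQ$ that consists of
\begin{enumerate}[label=(\alph*)]
\item\label{q:light} the paths of mass less than $L$ that are quiet under $N_i$, and
\item\label{q:short} the paths all of whose subpaths have the form $\pi^{BL}(x,y)$.
\end{enumerate}
This family is closed and has at most $q_i+1\le n$ paths per ordered pair. Thus $|\cQ|\le n^3\le B^D$, and the lemma applies with cost $O(B^4)$.

Now let $R=\pi_{G\setminus F}(a,b)$, with $|F|\le k$, be $F$-quiet under $N_{i+1}$, and suppose that its interior has mass less than $BL$. Any subpath of $R$ that avoids $Z$ has mass less than $L$, so it is of kind~\ref{q:light}. If the interior avoids $Z$, it is therefore empty or in $\cQ$. Otherwise, let $x$ and $y$ be its first and last vertices in $Z$. The parts of the interior before $x$ and after $y$ are empty or of kind~\ref{q:light}.

We claim that $R[x,y]$ is of kind~\ref{q:short}. The vertices of $\pi^{2BL}(x,y)$ watch $R[x,y]$, so they avoid $F$. This path is no longer than $R[x,y]=\pi_{G\setminus F}(x,y)$, and hence the two paths are equal. Suppose that a subpath $R[x',y']$ of $R[x,y]$ differed from $\pi^{BL}(x',y')$. Substituting the latter and removing cycles would give a shorter $x$-to-$y$ path of mass less than $2BL$, a contradiction.

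So the interior of $R$ splits into at most three paths of $\cQ$. Lemma~\ref{lem:three}, with $\theta=q_i+1$, bounds the number of such paths by $q_{i+1}$. There are $D=O(1)$ steps, which gives the stated cost.
\end{proof}

If $q_D<n$, Lemma~\ref{lem:scales} and Theorem~\ref{thm:reduction} give labels of size $O(k^4q_Dhn^\eps)$. If $q_D\ge n$, the whole graph fits within this bound. We can therefore take $C=(12\kappa)^D+4$ in the next theorem. The construction enumerates all fault sets, so we do not claim polynomial preprocessing time when $k$ is unbounded.

\begin{theorem}\label{thm:many}
For every $\eps>0$ there is a constant $C$ such that the following holds for all $k\ge1$. Every $n$-vertex directed weighted graph with no negative cycles and an elimination forest of height $h$ has $k$-fault distance labels of size $O(k^Chn^\eps)$. In particular, planar graphs have labels of size $n^{1/2+o(1)}$ whenever $k=n^{o(1)}$.
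\end{theorem}

\paragraph{An unlimited number of faults.}
A query with many faults also supplies many labels, and together they can hold the entire graph.

\begin{theorem}\label{thm:all}
There is a constant $\delta>0$ such that every $n$-vertex directed weighted planar graph $G$ without negative cycles has labels of size $O(n^{1-\delta})$ with the following property. For all $u,v$ and every $F\subseteq V$, the labels of $F\cup\{u,v\}$ determine the $u$-to-$v$ distance in $G\setminus F$.
\end{theorem}

\begin{proof}
Let $C$ be the constant of Theorem~\ref{thm:many} for $\eps=1/4$. Put $\delta=1/(4C+4)$ and $k=\lceil n^\delta\rceil$. That theorem handles $|F|\le k$ with labels of size $O(k^Cn^{3/4})=O(n^{1-\delta})$.

For larger $F$ we add a Reed--Solomon code. Regard words as elements of a finite field with at least $n$ elements, and give every vertex a distinct field element. The graph can be written in $O(n)$ words. Cut this description into $O(n/k)$ blocks of $k$ words, and view each block as a polynomial of degree less than $k$. Each vertex stores its field element and the values of all the polynomials there, which takes $O(n^{1-\delta})$ words. If $|F|>k$, interpolation recovers $G$ from the labels of $F$, and the distance is computed directly.
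\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ACG} I.~Abraham, S.~Chechik and C.~Gavoille. Fully dynamic approximate distance oracles for planar graphs via forbidden-set distance labels. In \emph{STOC}, 2012.

\bibitem{AST} N.~Alon, P.~Seymour and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.}, 3, 1990.

\bibitem{BCGMW} A.~Bar-Natan, P.~Charalampopoulos, P.~Gawrychowski, S.~Mozes and O.~Weimann. Fault-tolerant distance labeling for planar graphs. \emph{Theoret. Comput. Sci.}, 918:48--59, 2022. arXiv:2102.07154.

\bibitem{BK} A.~Bernstein and D.~Karger. A nearly optimal oracle for avoiding failed vertices and edges. In \emph{STOC}, 2009.

\bibitem{BP} G.~Bodwin and M.~Parter. Restorable shortest path tiebreaking for edge-faulty graphs. arXiv:2102.10174, 2021.

\bibitem{BoCGMW} I.~Boneh, S.~Chechik, S.~Golan, S.~Mozes and O.~Weimann. \~Optimal fault-tolerant labeling for reachability and approximate distances in directed planar graphs. In \emph{STOC}, 2025. arXiv:2503.18474.

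\bibitem{CMT} P.~Charalampopoulos, S.~Mozes and B.~Tebeka. Exact distance oracles for planar graphs with failing vertices. In \emph{SODA}, 2019.

\bibitem{Clarkson} K.~L.~Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM}, 42, 1995.

\bibitem{CT} B.~Courcelle and A.~Twigg. Compact forbidden-set routing. In \emph{STACS}, 2007.

\bibitem{DTCR} C.~Demetrescu, M.~Thorup, R.~A.~Chowdhury and V.~Ramachandran. Oracles for distances avoiding a failed node or link. \emph{SIAM J. Comput.}, 37, 2008.

\bibitem{DG} D.~Dey and M.~Gupta. Nearly optimal fault tolerant distance oracle. In \emph{STOC}, 2024.

\bibitem{DP} R.~Duan and S.~Pettie. Dual-failure distance and connectivity oracles. In \emph{SODA}, 2009.

\bibitem{DR} R.~Duan and H.~Ren. Maintaining exact distances under multiple edge failures. In \emph{STOC}, 2022.

\bibitem{GPPR} C.~Gavoille, D.~Peleg, S.~P\'erennes and R.~Raz. Distance labeling in graphs. \emph{J. Algorithms}, 53, 2004.

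\bibitem{HLRS} B.~Haeupler, Y.~Long, A.~Roeyskoe and T.~Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.

\bibitem{KNR} S.~Kannan, M.~Naor and S.~Rudich. Implicit representation of graphs. \emph{SIAM J. Discrete Math.}, 5, 1992.

\bibitem{LT} R.~J.~Lipton and R.~E.~Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 36, 1979.

\bibitem{Long} Y.~Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.

\bibitem{LPS} Y.~Long, S.~Pettie and T.~Saranurak. Connectivity labeling schemes for edge and vertex faults via expander hierarchies. In \emph{SODA}, 2025.

\bibitem{ST} D.~D.~Sleator and R.~E.~Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.}, 26, 1983.

\bibitem{WY} O.~Weimann and R.~Yuster. Replacement paths and distance sensitivity oracles via fast matrix multiplication. \emph{ACM Trans. Algorithms}, 9, 2013.

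\end{thebibliography}

\end{document}
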